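\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand\labelenumi{\textup{\alph{enumi})}}

\begin{document}

\title[Thermal correlations and analyticity for quantum spin chains]{Decay of thermal correlations and analyticity for long-range quantum spin chains}
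\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Gibbs states of quantum spin chains with interactions of infinite range, at an arbitrary positive temperature. For $k$-body interactions of order $r^{-\alpha}$, $\alpha>2$, we show that the correlations of local observables are at most of order $r^{-\alpha}$, which is optimal. More generally, a regular decay profile is inherited by the correlations at all temperatures exactly when it is subexponential. For exponentially decaying many-body interactions we prove exponential clustering at all temperatures. In all of these cases the partition function has no zeros near the positive axis, and the free energy of a translation invariant chain is analytic. This excludes the thermal phase transitions left open by P\'erez-Garc\'ia and P\'erez-Hern\'andez. The proofs dominate the correlations by the resolvent kernel of a jump process, using a formula that replaces imaginary time by real time.
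\end{abstract}

\maketitle

\section{Introduction and presentation of results}\label{sec:intro}

Araki \cite{Araki69} proved in 1969 that a translation invariant quantum spin chain of finite range has no thermal phase transition: at every temperature the free energy is analytic and the correlations decay exponentially. For infinite range, the equilibrium state remains unique as long as the energy across a cut is bounded \cite{Araki75,Kishimoto}. Much less is known about the two conclusions of Araki's theorem. To our knowledge, the strongest results are the following.
\begin{itemize}
\item For \textbf{exponentially decaying interactions}, P\'erez-Garc\'ia and P\'erez-Hern\'andez \cite{PGPH} obtain exponential clustering above a threshold temperature, see also \cite{CMTW}. They leave open whether a phase transition can occur below it. For $k$-body interactions, Kimura and Kuwahara \cite{KK} obtain a stretched exponential bound at all temperatures.
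\item For $k$-body \textbf{power-law interactions} of order $r^{-\alpha}$, $\alpha>2$, the bound in \cite{KK} is roughly $r^{2-\alpha}$. The rate $r^{-\alpha}$ is known at high temperature \cite{KKS}.
\end{itemize}
For classical chains, analyticity in the whole range $\alpha>2$ is a theorem of Dobrushin \cite{Dobrushin}, see also \cite{CO}. This raises the question \emph{whether quantum chains of infinite range have an analytic free energy at all temperatures, and when their correlations decay as fast as the interaction.}

\bigskip
Kaleta, Schilling and Sztonyk \cite{KSS} answered a question of the same type for L\'evy operators. Under regularity assumptions, the resolvent kernel is comparable with the jump density for every value of the spectral parameter precisely when that density is subexponential. Their idea is to separate short from long jumps at a scale chosen \emph{after} the spectral parameter. The short jumps obey an exponential bound, and the long ones are controlled by a convolution functional $K_f$ that is small at large scales. We carry this idea over to quantum chains, with the temperature in the role of the spectral parameter.

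Each site $x\in\Z$ carries the Hilbert space $\mathbb C^D$, and $\Acal_X$ is the algebra of operators acting on a finite set $X\subset\Z$. An \textbf{interaction} $\Phi$ assigns a self-adjoint $\Phi_Z\in\Acal_Z$ to every finite non-empty $Z\subset\Z$. Translation invariance is not assumed. For finite $\Lambda\subset\Z$ and $\beta\geq0$, the Hamiltonian, the \textbf{Gibbs state} and the \textbf{covariance} are
\[
H_\Lambda=H^\Phi_\Lambda=\sum_{Z\subset\Lambda}\Phi_Z,\qquad
\langle A\rangle=\frac{\tr(Ae^{-\beta H_\Lambda})}{\tr e^{-\beta H_\Lambda}},\qquad
\Cov_{\Lambda,\beta}(A,B)=\langle AB\rangle-\langle A\rangle\langle B\rangle .
\]
Let $n(Z,\ell)$ be the least number of intervals of $\ell$ sites that cover $Z$. We measure the decay of $\Phi$ by a \textbf{profile} $f$, subject to two conditions.
\begin{itemize}
\item[\textbf{(A1)}] The function $f:\Z\to(0,\infty)$ is even, decreasing on $\N_0$, and $\sum_{r\geq1}rf(r)<\infty$.
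\item[\textbf{(A2)}] For every $M\geq1$ there are $\ell_M\in\N$ and $J_M<\infty$ such that
\[
\sum_{Z\ni x,y}M^{n(Z,\ell_M)}\|\Phi_Z\|\leq J_Mf(x-y),\quad x,y\in\Z .
\]
\end{itemize}
For a \textbf{$k$-body} interaction, that is, $\Phi_Z=0$ whenever $|Z|>k$, condition (A2) just says that $\sum_{Z\ni x,y}\|\Phi_Z\|\leq Jf(x-y)$ for some $J$. It also covers all many-body interactions that decay exponentially in the diameter, see Section~\ref{sec:exp}.

The first theorem needs, in addition, the lattice form of the convolution condition from \cite{KSS}.
\begin{itemize}
\item[\textbf{(A3)}] $K_f(0)<\infty$ and $\lim_{r\to\infty}K_f(r)=0$, where
\[
K_f(r):=\sup_{x\in\Z}\frac1{f(x)}\sum_{|y|\geq r,\ |x-y|\geq r}f(y)f(x-y).
\]
\end{itemize}
Power laws with $\alpha>2$ and stretched exponentials satisfy (A1) and (A3), see Section~\ref{sec:appl}.

\begin{theorem}\label{th:subexp}
Let $f$ satisfy \textup{(A1)} and \textup{(A3)}. The following two assertions are equivalent.
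\begin{enumerate}
\item The profile is subexponential: $r^{-1}\log f(r)\to0$ as $r\to\infty$.
\item For every $D$, every interaction satisfying \textup{(A2)} and every $\beta_0>0$ there is $C<\infty$ such that
\begin{equation}\label{eq:main}
|\Cov_{\Lambda,\beta}(A,B)|\leq C\|A\|\|B\|\sum_{x\in X}\sum_{y\in Y}f(x-y)
\end{equation}
for all $\beta\in[0,\beta_0]$, finite $\Lambda$, disjoint intervals $X,Y\subset\Lambda$, and $A\in\Acal_X$, $B\in\Acal_Y$.
\end{enumerate}
\end{theorem}

For a power law and supports at distance $r$, the sum in \eqref{eq:main} is $O(r^{2-\alpha})$ however long $X$ and $Y$ are. For supports of bounded length it is $O(r^{-\alpha})$, and this rate is attained by Ising ferromagnets (Lemma~\ref{lem:ising}).

An exponential profile cannot be inherited at all temperatures. Our second result shows that only the value of the rate is lost.

\begin{theorem}[exponential clustering at all temperatures]\label{th:exp}
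Assume that
\begin{equation}\label{eq:expdecay}
\sup_{x\in\Z}\sum_{Z\ni x}e^{2\kappa\diam Z}\|\Phi_Z\|<\infty
\end{equation}
for some $\kappa>0$. For every $\beta_0>0$ there are $C,\mu\in(0,\infty)$ such that
\[
|\Cov_{\Lambda,\beta}(A,B)|\leq C\|A\|\|B\|e^{-\mu\dist(X,Y)}
\]
for all $\beta\in[0,\beta_0]$, finite $\Lambda$, disjoint intervals $X,Y\subset\Lambda$, and $A\in\Acal_X$, $B\in\Acal_Y$.
\end{theorem}

No relation between $\kappa$ and $\beta_0$ is required, and there is no bound on $|Z|$. The third result is a quantum counterpart of Dobrushin's theorem, and it applies in both regimes.

\begin{theorem}[absence of zeros]\label{th:zeros}
Let $f$ satisfy \textup{(A1)}, and let the interactions $\Phi$ and $\Psi$ satisfy \textup{(A2)}. For every $\beta_0>0$ there is $\delta>0$ such that
\[
\tr\exp\big(-\beta H^\Phi_\Lambda-zH^\Psi_\Lambda\big)\neq0
\]
for all $\beta\in[0,\beta_0]$, all complex $z$ with $|z|\leq\delta$, and all finite $\Lambda$.
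\end{theorem}

Araki's proof rests on the locality of the evolution in imaginary time. For infinite range the available estimates of this kind break down at a finite time, which is the origin of the threshold in \cite{PGPH}. We avoid them by Lemma~\ref{lem:real}, an exact formula for a perturbed Gibbs state that involves only the \emph{real-time} evolution of the \emph{unperturbed} Hamiltonian. It is related to Hastings' quantum belief propagation \cite{Hastings}, which uses the perturbed evolutions, and to the use of complex interpolation for trace inequalities in \cite{SBT}. We have not seen the formula itself in the literature.

If the unperturbed Hamiltonian consists of decoupled blocks, then no term of the perturbation ever leaves the blocks that it touches. This permits a block expansion in the spirit of the classical work of Cassandro and Olivieri \cite{CO}. The outcome, Theorem~\ref{th:resolvent}, bounds the covariance by the resolvent kernel of a compound Poisson process, to which the argument of \cite{KSS} applies.

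Two limitations should be mentioned. Unlike \cite{KK}, we do not track the dependence of the constants on the temperature. Moreover, for slowly decaying interactions with unbounded $|Z|$, condition (A2) is stronger than the single exponential weight in $|Z|$ that suffices for classical chains.

Section~\ref{sec:appl} contains applications and examples. Section~\ref{sec:gibbs} proves the real-time formula and a qualitative mixing property, and Section~\ref{sec:blocks} develops the expansion. Theorems~\ref{th:subexp} and~\ref{th:exp} are proved in Sections~\ref{sec:subexp} and~\ref{sec:exp}. Theorem~\ref{th:zeros} and its corollaries are proved in Section~\ref{sec:analytic}.

\subsection*{Notation}
Intervals are intervals of integers. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_1$ for the trace norm and $*$ for convolution on $\Z$. The constant $C$ may change from line to line.

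\section{Applications to the free energy and examples}\label{sec:appl}

The bounds in Theorems~\ref{th:subexp} and~\ref{th:exp} are uniform in $\Lambda$, so they hold for every infinite-volume limit of the Gibbs states. For a translation invariant interaction with $\sum_{Z\ni0}\|\Phi_Z\|<\infty$, the \textbf{pressure}
\[
p(\Phi)=\lim_{N\to\infty}\frac1N\log\tr\exp\big(-H^\Phi_{[1,N]}\big)
\]
exists \cite[Section 6.2.4]{BR}. The free energy per site is $-p(\beta\Phi)/\beta$.

\begin{corollary}[no thermal phase transition]\label{cor:pressure}
Let $\Phi$ and $\Psi$ be translation invariant. Assume that both satisfy \textup{(A2)} with a profile as in \textup{(A1)}; this is the case if both satisfy \eqref{eq:expdecay}. Then $\beta\mapsto p(\beta\Phi)$ is real analytic on $(0,\infty)$, and $s\mapsto p(\Phi+s\Psi)$ is real analytic on $\mathbb R$.
\end{corollary}

\begin{corollary}[energy fluctuations]\label{cor:energy}
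Assume \textup{(A1)} and \textup{(A2)}, and let $\beta>0$. There are $C,c>0$ such that, for every finite $\Lambda$ and $n\geq1$, the $n$th cumulant of $H_\Lambda$ in the Gibbs state is at most $C^nn!\,|\Lambda|$ in modulus, and
\[
\big\langle\mathbf 1\{|H_\Lambda-\langle H_\Lambda\rangle|\geq s\}\big\rangle\leq2e^{-cs^2/|\Lambda|},\quad s\geq0 .
\]
\end{corollary}

\begin{example}[long-range Heisenberg chains]\label{ex:power}
Let $f(r)=(1+|r|)^{-\alpha}$ with $\alpha>2$. One of $|y|$ and $|x-y|$ is at least $|x|/2$, so $K_f(r)\leq2^{\alpha+1}\sum_{|y|\geq r}f(y)$. Hence (A1) and (A3) hold. Consider
\[
H=\sum_{x<y}\sum_{a,b=1}^3J^{ab}_{xy}\sigma^a_x\sigma^b_y+\sum_x\sum_{a=1}^3h^a_x\sigma^a_x,\qquad|J^{ab}_{xy}|\leq J|x-y|^{-\alpha},
\]
with Pauli matrices $\sigma^a_x$, real couplings and bounded real fields. At every temperature
\[
|\Cov_{\Lambda,\beta}(\sigma_x^a,\sigma_y^b)|\leq C|x-y|^{-\alpha},
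\]
and the free energy is analytic if the chain is translation invariant. This includes dipolar ($\alpha=3$) and van der Waals ($\alpha=6$) chains. For $\alpha=2$ the Ising chain has a phase transition \cite{FS}.
\end{example}

\begin{example}[stretched exponential and exponential profiles]\label{ex:stretched}
Let $f(r)=\exp(-\kappa|r|^\tau)$ with $\kappa>0$ and $0<\tau<1$. For $a\geq b\geq0$ we have $(a+b)^\tau\leq a^\tau+\tau b^\tau$, and therefore
\[
f(a)f(b)\leq f(a+b)\exp\big(-\kappa(1-\tau)b^\tau\big).
\]
This gives (A3). By Theorem~\ref{th:subexp}, local correlations decay with the same $\tau$ and the same $\kappa$ as the interaction, at every temperature. For $\tau=1$ the decay is exponential by Theorem~\ref{th:exp}, but Lemma~\ref{lem:ising} shows that its rate can tend to zero as $\beta\to\infty$.
\end{example}

\section{Gibbs states and real-time evolution}\label{sec:gibbs}

In this section and the next we assume (A1) and (A2). We call $D$, $f$ and $(\ell_M,J_M)_{M\geq1}$ the \textbf{data}. Apart from the parameters shown, all constants depend on the data only. Replacing $\Phi$ by $\beta\Phi$ and $J_M$ by $\max\{1,\beta_0\}J_M$, we may take $\beta=1$. Deleting terms of $\Phi$ preserves (A2) with the same data.

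An integer $c$ is regarded as a \textbf{cut} between the sites $c-1$ and $c$. A set $Z$ \textbf{crosses} $c$ if $\min Z<c\leq\max Z$. Put $F(r)=\sum_{s\geq r}sf(s)$, which tends to $0$ as $r\to\infty$. Since $n(Z,\ell)$ decreases in $\ell$, condition (A2) with $x=\min Z$ and $y=\max Z$ gives
\begin{equation}\label{eq:surface}
\sum_{Z\text{ crosses }c,\ \diam Z\geq r}M^{n(Z,\ell)}\|\Phi_Z\|\leq J_MF(r),\quad\ell\geq\ell_M .
\end{equation}
In particular, the terms crossing a given cut have total norm at most $S:=J_1F(1)$.

For a bounded measurable matrix-valued function $Q$ on $(0,1)$, define the ordered exponential
\[
E_Q(a,b)=\sum_{n\geq0}(-1)^n\int_{a<v_1<\dots<v_n<b}Q(v_1)\cdots Q(v_n)\,dv_1\cdots dv_n .
\]
It satisfies $E_Q(0,v)E_Q(v,1)=E_Q(0,1)$. If $\|Q(v)\|,\|Q'(v)\|\leq s$ for all $v$, then
\begin{equation}\label{eq:ordered}
\|E_Q(a,b)^{\pm1}\|\leq e^{s(b-a)},\qquad\|E_Q(a,b)-E_{Q'}(a,b)\|\leq e^{s(b-a)}\int_a^b\|Q-Q'\|\,dv .
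\end{equation}

Let $H_0$ be a self-adjoint matrix and $\rho=e^{-H_0}/\tr e^{-H_0}$. For $0<v<1$ set
\[
\lambda(v)=\frac1\pi\log(2\sin\pi v),\qquad\hat O(v)=e^{i\lambda(v)H_0}Oe^{-i\lambda(v)H_0}.
\]
As $\lambda(v)$ is real, $\|\hat O(v)\|=\|O\|$. Given a further matrix $V$, write
\[
T_v(O)=\tr\big(\rho\,E_{\hat V}(0,v)\,\hat O(v)\,E_{\hat V}(v,1)\big),\qquad T=T_v(1)=\tr\big(\rho\,E_{\hat V}(0,1)\big).
\]

\begin{lemma}\label{lem:real}
For arbitrary matrices $V$ and $O$,
\begin{equation}\label{eq:real}
\frac{\tr(Oe^{-H_0-V})}{\tr e^{-H_0}}=\int_0^1T_v(O)\,dv,\quad\text{in particular}\quad\frac{\tr e^{-H_0-V}}{\tr e^{-H_0}}=T .
\end{equation}
If $V$ is self-adjoint, then $T\geq e^{-\|V\|}$, and the covariance in the Gibbs state of $H_0+V$ is
\begin{equation}\label{eq:cov}
\Cov(A,B)=\frac1{T^2}\int_0^1\big[T_v(AB)\,T-T_v(A)\,T_v(B)\big]\,dv .
\end{equation}
\end{lemma}

\begin{proof}
By the Dyson expansion, the left-hand side of \eqref{eq:real} equals
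\[
\sum_{n\geq0}(-1)^n\int_{0<u_1<\dots<u_n<1}\tr\big(O\rho^{u_1}V\rho^{u_2-u_1}\cdots V\rho^{1-u_n}\big)\,du_1\cdots du_n .
\]
Fix $0=u_0<u_1<\dots<u_n<u_{n+1}=1$. For $|w|<1$ and $0\leq j\leq n$ define, with the principal logarithm,
\[
z_j(w)=u_j+\frac1{i\pi}\log\big(1-we^{-2\pi iu_j}\big),\qquad
h(w)=\tr\big(O\rho^{z_1-z_0}V\rho^{z_2-z_1}\cdots V\rho^{1+z_0-z_n}\big).
\]
The real parts of the $z_j$ are bounded, so $h$ is bounded and analytic in the unit disc. It extends continuously to all but finitely many boundary points. Hence the integrand above, which is $h(0)$, equals $\int_0^1h(e^{2\pi i\theta})\,d\theta$.

Let $u_m<\theta<u_{m+1}$, and let $v_j\in(0,1)$ be the fractional part of $u_j-\theta$. From $1-e^{-2\pi iv}=2\sin(\pi v)e^{i\pi(1/2-v)}$ we get
\[
z_j(e^{2\pi i\theta})=\begin{cases}\theta-\frac12-i\lambda(v_j),&j\leq m,\\ \theta+\frac12-i\lambda(v_j),&j>m.\end{cases}
\]
Thus one exponent of $\rho$ in $h$ has real part $1$, and all others are purely imaginary. By cyclicity of the trace,
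\[
h(e^{2\pi i\theta})=\tr\big(\rho\,\hat V(v_{m+1})\cdots\hat V(v_n)\,\hat O(v_0)\,\hat V(v_1)\cdots\hat V(v_m)\big).
\]
The substitution $(\theta,u_1,\dots,u_n)\mapsto(v_0,\dots,v_n)$ preserves Lebesgue measure. It maps the region where $u_m<\theta<u_{m+1}$ bijectively onto
\[
\{0<v_{m+1}<\dots<v_n<v_0<v_1<\dots<v_m<1\}.
\]
Summing over $m$ and $n$, which is justified by absolute convergence, we obtain \eqref{eq:real}.

For self-adjoint $V$, the bound on $T$ follows from $H_0+V\leq H_0+\|V\|$ and the min-max principle. Finally, apply \eqref{eq:real} to two independent copies of the system, with $O=A\otimes B$. This gives $T^2\langle A\rangle\langle B\rangle=\int_0^1T_v(A)T_v(B)\,dv$, and \eqref{eq:cov} follows.
\end{proof}

From now on $H_0$ is a sum of some of the terms $\Phi_Z$ in a finite volume. The \textbf{window} $W(c,R)$ is the part of $[c-R,c+R)$ in that volume, and $\Pi_{c,R}$ is the normalised partial trace over all other sites. It is a contraction that preserves self-adjointness.

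\begin{lemma}\label{lem:local}
There are numbers $\vartheta(r,R)$ and $\eta(R)$, which tend to $0$ as $R\to\infty$ for fixed $r$, with the following properties.
\begin{enumerate}
\item If $O\in\Acal_{W(c,r)}$ and $R>r$, then $\int_0^1\|\hat O(v)-\Pi_{c,R}\hat O(v)\|\,dv\leq\vartheta(r,R)\|O\|$.
\item If $V$ is a sum of some of the terms crossing $c$, then $\int_0^1\|\hat V(v)-\Pi_{c,R}\hat V(v)\|\,dv\leq\eta(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (A1) we have $f(r)\leq C(1+|r|)^{-2}$. The Lieb--Robinson bound \cite[Theorem 2.1]{NOS} therefore gives, for operators $O$ and $U$ with disjoint supports $X$ and $Y$,
\[
\big\|[e^{itH_0}Oe^{-itH_0},U]\big\|\leq C\|O\|\|U\|e^{C|t|}\sum_{x\in X,\,y\in Y}(1+|x-y|)^{-2},\quad t\in\mathbb R .
\]
The map $\Pi_{c,R}$ is the average of the conjugations by unitaries $U$ supported outside $W(c,R)$. So the integrand in a) is at most $\|O\|\min\{2,Cre^{C|\lambda(v)|}/(R-r)\}$, and a) follows by dominated convergence.

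In b), the terms of diameter less than $r$ lie in $\Acal_{W(c,r)}$, and the others have total norm at most $J_1F(r)$. We may thus take $\eta(R)=\min_{1\leq r<R}\big(S\vartheta(r,R)+2J_1F(r)\big)$.
\end{proof}

Next we show that the two ends of a long interval are almost independent. No rate is needed. The use of two copies and positivity in the proof is modelled on \cite{KK}. For an interval $I$ let $\rho_I=e^{-H_I}/\tr e^{-H_I}$. Given $R$, let $I^-$ and $I^+$ be the first and the last $R$ sites of $I$. Denote by $\rho_I^-$, $\rho_I^+$ and $\rho_I^{-+}$ the marginals of $\rho_I$ on $I^-$, $I^+$ and $I^-\cup I^+$.

\begin{lemma}\label{lem:mixing}
For all $R\in\N$ and $\eps>0$ there is $\ell_0=\ell_0(R,\eps)\geq2R$ such that
\[
\|\rho_I^{-+}-\rho_I^-\otimes\rho_I^+\|_1\leq\eps\quad\text{for every interval $I$ with }|I|\geq\ell_0 .
\]
\end{lemma}

\begin{proof}
The dimension $D^{2R}$ is fixed. By equivalence of norms, it suffices to show that $\Cov_{I,1}(A,B)\to0$ as $|I|\to\infty$, uniformly over the interactions with the given data and over $A\in\Acal_{I^-}$, $B\in\Acal_{I^+}$ of norm at most $1$.

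Fix $m\in\N$ and $R'>R$, and let $I=[c_0,c_{m+1})$ have at least $2(m+1)R'$ sites. Divide it by cuts $c_1<\dots<c_m$ into pieces of at least $2R'$ sites. Let $H_0$ be the sum of the terms contained in a single piece. Then $H_I=H_0+V$ with $V=\sum_{j=1}^mV_j$, where $V_j$ collects the terms for which $c_j$ is the first of these cuts to be crossed. The operators
\[
A'(v)=\Pi_{c_0,R'}\hat A(v),\qquad Q_j(v)=\Pi_{c_j,R'}\hat V_j(v),\qquad B'(v)=\Pi_{c_{m+1},R'}\hat B(v)
\]
are supported in disjoint windows.

Put $E_j=E_{Q_j}(0,1)$. Since $Q_j(v)=Q_j(v)^*=Q_j(1-v)$, we have $E_j=E_{Q_j}(\frac12,1)^*E_{Q_j}(\frac12,1)$. By \eqref{eq:ordered},
\begin{equation}\label{eq:positive}
e^{-S}\leq E_j\leq e^S .
\end{equation}

In \eqref{eq:cov} replace $\hat V$, $\hat A$, $\hat B$ by $\sum_jQ_j$, $A'$, $B'$. Then $T$ becomes $T'=\tr(\rho\prod_jE_j)$, and both $T$ and $T'$ are at least $e^{-mS}$. By \eqref{eq:ordered} and Lemma~\ref{lem:local}, the right-hand side of \eqref{eq:cov} changes by at most $C(m)(\eta(R')+\vartheta(R,R'))$. The new integrand is
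\[
\frac12\tr\Big[(\rho\otimes\rho)\,(A'\otimes1-1\otimes A')\,(B'\otimes1-1\otimes B')\prod_{j=1}^m(E_j\otimes E_j)\Big].
\]
We may replace the factors $E_j\otimes E_j$, one after another, by $\tilde E_j=E_j\otimes E_j-e^{-2S}$. Indeed, the difference at step $j$ has a scalar in the $j$th window. It therefore factorises at $c_j$, and the left factor vanishes because it is odd under the exchange of the two copies.

By \eqref{eq:positive}, $0\leq\tilde E_j\leq(1-e^{-4S})E_j\otimes E_j$. As the supports are disjoint, the new integrand is at most $2(1-e^{-4S})^m(T')^2$ in modulus. Hence
\[
|\Cov_{I,1}(A,B)|\leq2(1-e^{-4S})^m+C(m)\big(\eta(R')+\vartheta(R,R')\big).
\]
Choose first $m$ and then $R'$ large.
\end{proof}

\section{The block expansion}\label{sec:blocks}

Let $\Psi$ be a second interaction with the same data. We fix the scales in the following order. Put
\[
L_0=4e^{2S},\qquad L=8L_0,\qquad M=L^3,\qquad\eps=\frac1{600M}.
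\]
Choose $R$ with $e^{\eta(R)}-1\leq\eps$. Then choose $\ell\geq\max\{\ell_0(R,\eps),\ell_M\}$, and finally $\delta>0$, so that
\begin{equation}\label{eq:scales}
9e^SJ_MF(\ell)\leq\frac1{80},\qquad12\ell\delta J_Mf(0)\leq\frac1{80}.
\end{equation}

Given $\Lambda$, delete all terms of $\Phi$ and $\Psi$ that are not contained in it. Adding non-interacting spins does not change covariances and multiplies partition functions by a positive constant. We may therefore assume that $\Lambda$ is an interval made of \textbf{standard blocks} $[j\ell,(j+1)\ell)$. We treat $H^\Phi_\Lambda+zH^\Psi_\Lambda$ in two situations at once.
\begin{itemize}
\item[(I)] Here $|z|\leq\delta$, and the blocks are the standard ones.
\item[(II)] Here $z=0$, and $A\in\Acal_X$, $B\in\Acal_Y$ have norm at most $1$, where $X,Y\subset\Lambda$ are intervals with $\dist(X,Y)\geq4\ell$. The standard blocks meeting $X$ are merged into one block $I_A$, and those meeting $Y$ into one block $I_B$. These two blocks are not neighbours.
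\end{itemize}

Let $\Ccal$ be the set of cuts that bound a block. Take $H_0=\sum_IH^\Phi_I$, the sum being over the blocks, so that $\rho=\bigotimes_I\rho_I$. Put $V=H^\Phi_\Lambda+zH^\Psi_\Lambda-H_0$. The evolution under $H_0$ preserves the algebra of every block.

For $c\in\Ccal$ let $V_c$ be the sum of the terms $\Phi_Z$ that cross $c$ and no other cut in $\Ccal$; at the two ends of $\Lambda$ it is zero. Set
\[
Q_c=\Pi_{c,R}\hat V_c,\qquad\zeta_c=\tr\big(\rho\,E_{Q_c}(0,1)\big).
\]
The windows $W(c,R)$, $c\in\Ccal$, are disjoint. For a block $I$, let $\Delta_I$ be the tensor product of $\rho_I^{-+}-\rho_I^-\otimes\rho_I^+$ with the maximally mixed state on the rest of $I$, and put $\sigma_I=\rho_I-\Delta_I$. Then $\|\Delta_I\|_1\leq\eps$ and $\|\sigma_I\|_1\leq2$. The marginal of $\sigma_I$ on $I^-\cup I^+$ is $\rho_I^-\otimes\rho_I^+$.

Everything other than the $Q_c$ and the $\sigma_I$ is treated as a \textbf{defect}. A defect $\gamma$ occupies certain blocks and is of one of four types:
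\begin{itemize}
\item[(i)] $U_\gamma=\hat V_c-Q_c$ for an inner cut $c\in\Ccal$, occupying the two blocks next to $c$;
\item[(ii)] $\Delta_I$ for a block $I$, occupying $I$;
\item[(iii)] $U_\gamma=\hat\Phi_Z$ for a set $Z$ crossing at least two cuts in $\Ccal$, occupying the blocks that meet $Z$;
\item[(iv)] in situation (I) only, $U_\gamma=z\hat\Psi_Z$ for any $Z$, occupying the blocks that meet $Z$.
\end{itemize}
Thus $\hat V=\sum_cQ_c+\sum_\gamma U_\gamma$, and each $U_\gamma(v)$ is supported in the blocks occupied by $\gamma$.

Let $\bar\gamma\subset\Ccal$ be the set of cuts bounding these blocks. An interval of $\ell$ sites meets at most two blocks, so $|\bar\gamma|\leq3n(Z,\ell)$ for types (iii) and (iv). Put $\eps_\gamma=\|\Delta_I\|_1$ for type (ii) and $\eps_\gamma=\exp(\int_0^1\|U_\gamma\|\,dv)-1$ otherwise. Define
\[
p_\gamma=3(4L_0)^{|\bar\gamma|}\eps_\gamma,\qquad q_\gamma=2^{|\bar\gamma|}p_\gamma=3L^{|\bar\gamma|}\eps_\gamma .
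\]
For type (iii) we have $\|\Phi_Z\|\leq S$, and hence
\begin{equation}\label{eq:long}
q_\gamma\leq3e^SM^{n(Z,\ell)}\|\Phi_Z\| .
\end{equation}

\begin{lemma}\label{lem:small}
For every $c\in\Ccal$ we have $|\zeta_c|\geq\frac12e^{-S}$ and $\sum_{\gamma:\,c\in\bar\gamma}q_\gamma\leq\frac1{20}$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:real} gives $\tr(\rho E_{\hat V_c}(0,1))\geq e^{-S}$. By \eqref{eq:ordered} and Lemma~\ref{lem:local}, this number differs from $\zeta_c$ by at most $e^S\eta(R)\leq\frac12e^{-S}$.

At most five defects of types (i) and (ii) have $c\in\bar\gamma$. They contribute at most $15M\eps=\frac1{40}$. A set $Z$ of type (iii) with $c\in\bar\gamma$ has diameter greater than $\ell$, and it crosses $c$ or one of its two neighbours in $\Ccal$. By \eqref{eq:surface} and \eqref{eq:long}, these sets contribute at most $9e^SJ_MF(\ell)$. A set $Z$ of type (iv) with $c\in\bar\gamma$ contains one of $2\ell$ given sites, and $\eps_\gamma\leq2\delta\|\Psi_Z\|$. By (A2), these sets contribute at most $12\ell\delta J_Mf(0)$. Now use \eqref{eq:scales}.
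\end{proof}

In situation (II) we add two \textbf{marks} $\ma$ and $\mb$. They stand for $\hat A(v)$ and $\hat B(v)$, occupy $I_A$ and $I_B$, and have $\eps_\ma=\eps_\mb=1$. The sets $\bar\ma$ and $\bar\mb$ are disjoint and have two elements each. Two defects or marks $\gamma,\gamma'$ are \textbf{adjacent} if $\bar\gamma\cap\bar\gamma'\neq\emptyset$, and connectedness refers to this relation. For a set $G$ of defects and marks, write $\bar G=\bigcup_{\gamma\in G}\bar\gamma$.

\begin{lemma}\label{lem:factor}
Fix $v\in(0,1)$. There are numbers $\omega(G)$, indexed by the sets of defects and marks, such that $\omega(\emptyset)=1$,
\begin{equation}\label{eq:omega}
\omega(G\cup G')=\omega(G)\omega(G')\ \text{ if }\ \bar G\cap\bar G'=\emptyset,\qquad|\omega(G)|\leq\prod_{\gamma\in G}L_0^{|\bar\gamma|}\eps_\gamma,
\end{equation}
and, for $O=1,A,B,AB$ with $G_O=\emptyset,\{\ma\},\{\mb\},\{\ma,\mb\}$ respectively,
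\begin{equation}\label{eq:expansion}
T_v(O)=\prod_{c\in\Ccal}\zeta_c\sum_G\omega(G\cup G_O).
\end{equation}
The sum is over all sets of defects, without marks. In situation \textup{(I)} only $O=1$ is considered.
\end{lemma}

\begin{proof}
Insert $\rho=\bigotimes_I(\sigma_I+\Delta_I)$ and $\hat V=\sum_cQ_c+\sum_\gamma U_\gamma$ into the series defining $T_v(O)$. Let $\omega(G\cup G_O)\prod_c\zeta_c$ be the sum of those terms in which every defect of $G$ occurs, and no other. Then \eqref{eq:expansion} holds by definition.

Now let $G$ be a set of defects and marks. For a component $P$ of $G$, let $\Omega_P$ be the union of the blocks occupied by $P$ and of the windows $W(c,R)$, $c\in\bar P$. A block meets only the windows of its own two cuts. Hence the sets $\Omega_P$ and the windows $W(c,R)$, $c\notin\bar G$, are pairwise disjoint.

Multiply each $U_\gamma$, $\gamma\in G$, by a scalar variable and omit all other $U_\gamma$. The ordered exponentials then factorise over the disjoint sets just described, and so does the part that has positive degree in every variable. The operator under the trace is therefore
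\[
\bigotimes_PE_P\otimes\bigotimes_{c\notin\bar G}E_{Q_c}(0,1),
\]
where $E_P\in\Acal_{\Omega_P}$ depends only on $P$. Replacing every operator in its series by its norm, we find
\[
\|E_P\|\leq e^{S|\bar P|}\prod_{\gamma\in P\text{ not of type (ii)}}\eps_\gamma .
\]

An unoccupied block $I$ carries $\sigma_I$, and the above operator acts on it only through $I^-$ and $I^+$. There $\sigma_I$ may be replaced by $\rho_I^-\otimes\rho_I^+$. So the trace factorises as well, each window with $c\notin\bar G$ contributes $\zeta_c$, and
\[
\omega(G)=\prod_P\frac{\tr(\varrho_PE_P)}{\prod_{c\in\bar P}\zeta_c}.
\]
Here $\varrho_P$ is the tensor product of $\Delta_I$ or $\sigma_I$ over the blocks occupied by $P$, and of the states $\rho_I^\pm$ over the remaining half-windows in $\Omega_P$. It depends only on $P$, which proves multiplicativity. Finally, $P$ occupies at most $|\bar P|$ blocks, $\|\sigma_I\|_1\leq2$ and $|\zeta_c|^{-1}\leq2e^S$. This gives the bound in \eqref{eq:omega}.
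\end{proof}

The next lemma is a standard estimate for polymer systems, in the tradition of Gruber and Kunz \cite{GK}. We include the short proof. For $\Gamma\subset\Ccal$, call a set $G$ of defects \textbf{rooted in} $\Gamma$ if every component $P$ of $G$ satisfies $\bar P\cap\Gamma\neq\emptyset$. Let $\Xi(\Gamma)$ be the sum of $\omega(G)$ over the sets of defects with $\bar G\subset\Gamma$.

\begin{lemma}\label{lem:polymer}
Let $\Gamma\subset\Ccal$.
\begin{enumerate}
\item The sum of $\prod_{\gamma\in G}p_\gamma$ over all $G$ rooted in $\Gamma$, including $G=\emptyset$, is at most $2^{|\Gamma|}$.
\item We have $\Xi(\Gamma)\neq0$, and $|\Xi(\Gamma\setminus\{c\})|\leq2|\Xi(\Gamma)|$ for every $c\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We restrict the sum to $|G|\leq n$ and use induction on $n$, for all $\Gamma$ simultaneously. Let $G_1$ consist of the $\gamma\in G$ with $\bar\gamma\cap\Gamma\neq\emptyset$. It is non-empty unless $G$ is empty, and $G\setminus G_1$ is rooted in $\bar G_1$. By the induction hypothesis and Lemma~\ref{lem:small}, the sum is at most
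\[
\sum_{G_1}2^{|\bar G_1|}\prod_{\gamma\in G_1}p_\gamma\leq\prod_{\gamma:\,\bar\gamma\cap\Gamma\neq\emptyset}(1+q_\gamma)\leq e^{|\Gamma|/20}\leq2^{|\Gamma|}.
\]

b) We use induction on $|\Gamma|$, starting from $\Xi(\emptyset)=1$. Singling out the component that touches $c$ gives
\[
\Xi(\Gamma)-\Xi(\Gamma\setminus\{c\})=\sum_{P\text{ connected},\ c\in\bar P\subset\Gamma}\omega(P)\,\Xi(\Gamma\setminus\bar P).
\]
By the induction hypothesis, $|\Xi(\Gamma\setminus\bar P)|\leq2^{|\bar P|-1}|\Xi(\Gamma\setminus\{c\})|$. By \eqref{eq:omega}, $2^{|\bar P|}|\omega(P)|\leq\prod_{\gamma\in P}p_\gamma$. The sets $P$ are non-empty and rooted in $\{c\}$, so by a) these products add up to at most $1$. Thus the right-hand side is at most $\frac12|\Xi(\Gamma\setminus\{c\})|$ in modulus, and both claims follow.
\end{proof}

We can now dominate the covariance by a resolvent kernel. If $\nu:\Z\to[0,\infty)$ has mass less than $1$, then
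\[
g=\sum_{n\geq0}\nu^{*n}
\]
is the resolvent kernel, at the parameter $1-\sum_x\nu(x)$, of the compound Poisson process with jump rates $\nu$.

\begin{theorem}\label{th:resolvent}
Assume \textup{(A1)}, \textup{(A2)} and
\begin{equation}\label{eq:shift}
\sup_{r\geq0}f(r)/f(r+1)<\infty .
\end{equation}
There are $C<\infty$ and $\nu:\Z\to[0,\infty)$, depending only on the data, such that $\sum_x\nu(x)\leq\frac12$, $\nu\leq Cf$, and
\[
|\Cov_{\Lambda,1}(A,B)|\leq C\|A\|\|B\|\sum_{x\in X}\sum_{y\in Y}(f*g*f)(x-y)
\]
for all finite $\Lambda$, disjoint intervals $X,Y\subset\Lambda$, and $A\in\Acal_X$, $B\in\Acal_Y$.
\end{theorem}

\begin{proof}
Since $f*g*f\geq f(0)f$, the estimate is trivial if $\dist(X,Y)<4\ell$. So we may assume that we are in situation (II).

\smallskip\noindent
\emph{Step 1: the marks must be connected.} By \eqref{eq:cov} and \eqref{eq:expansion}, the covariance is the integral over $v$ of
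\[
\frac1{\Xi(\Ccal)^2}\sum_{G,G'}\Big[\omega(G\cup\{\ma,\mb\})\,\omega(G')-\omega(G\cup\{\ma\})\,\omega(G'\cup\{\mb\})\Big].
\]
Consider the component of $\mb$ in $G\cup G'\cup\{\ma,\mb\}$, and let $P$ be the set of its defects. On the pairs $(G,G')$ for which this component does not contain $\ma$, exchange $G\cap P$ and $G'\cap P$. This is an involution that preserves $G\cup G'$. By \eqref{eq:omega}, it turns the first product into the second. So these pairs cancel.

For the other pairs, $P\cup\{\ma,\mb\}$ is connected. Fix $P$ and put $\Gamma=\bar P\cup\bar\ma\cup\bar\mb$. The sum over $G\setminus P$ and $G'\setminus P$ yields the factor $\Xi(\Ccal\setminus\Gamma)^2$. By Lemma~\ref{lem:polymer}.b), its modulus is at most $4^{|\Gamma|}|\Xi(\Ccal)|^2$. Each $\gamma\in P$ lies in $G$, in $G'$ or in both, and $L_0^{|\bar\gamma|}\eps_\gamma\leq1$. Therefore
\[
|\Cov_{\Lambda,1}(A,B)|\leq2(4L_0)^4\sum_{P:\ P\cup\{\ma,\mb\}\text{ connected}}\ \prod_{\gamma\in P}p_\gamma .
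\]

\smallskip\noindent
\emph{Step 2: reduction to paths.} In each $P$ choose a shortest chain $\ma,\gamma_1,\dots,\gamma_n,\mb$ of successively adjacent elements. The rest of $P$ is rooted in $\bar\ma\cup\bar\mb\cup\bar\gamma_1\cup\dots\cup\bar\gamma_n$. By Lemma~\ref{lem:polymer}.a), the sets $P$ with a given chain contribute at most $2^4\prod_iq_{\gamma_i}$.

Pick $c_0\in\bar\ma\cap\bar\gamma_1$, $c_n\in\bar\gamma_n\cap\bar\mb$, and $c_i\in\bar\gamma_i\cap\bar\gamma_{i+1}$ for $0<i<n$. As the chain is shortest, $c_1,\dots,c_{n-1}$ belong to $\Ccal_0:=\Ccal\setminus(\bar\ma\cup\bar\mb)$. With $q(c,c')=\sum_{\gamma:\,c,c'\in\bar\gamma}q_\gamma$ we obtain
\begin{equation}\label{eq:paths}
|\Cov_{\Lambda,1}(A,B)|\leq C\sum_{n\geq1}\ \sum_{c_0\in\bar\ma,\ c_n\in\bar\mb}\ \sum_{c_1,\dots,c_{n-1}\in\Ccal_0}\ \prod_{i=1}^nq(c_{i-1},c_i).
\end{equation}

\smallskip\noindent
\emph{Step 3: the jump rates.} Let $N_c$ be the union of the blocks next to $c$. By \eqref{eq:long} and (A2), the defects of type (iii) contribute to $q(c,c')$ at most
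\[
3e^SJ_M\sum_{x\in N_c,\ y\in N_{c'}}f(x-y).
\]
Those of types (i) and (ii) contribute only if $\dist(N_c,N_{c'})\leq1$. Moreover, $q(c,c')\leq\frac1{20}$ by Lemma~\ref{lem:small}.

Let $X_c$ be $X$, $Y$ or $\{c\}$, according as $c$ lies in $\bar\ma$, $\bar\mb$ or $\Ccal_0$. Every point of $N_c$ is within distance $2\ell$ of $X_c$. So \eqref{eq:shift} gives
\begin{equation}\label{eq:ends}
q(c,c')\leq C\sum_{x\in X_c,\ y\in X_{c'}}f(x-y),\quad c,c'\in\Ccal .
\end{equation}
For $c,c'\in\Ccal_0$ the neighbouring blocks are standard. Hence $q(c,c')\leq\nu(c'-c)$, where $\nu=0$ outside $\ell\Z$ and, for $s\in\ell\Z$,
\[
\nu(s)=\begin{cases}\frac1{20},&|s|\leq2\ell,\\[2pt] 3e^SJ_M\sum_{x,y\in[-\ell,\ell)}f(s+y-x),&|s|\geq3\ell.\end{cases}
\]
The function $\nu$ is even, and $\nu\leq Cf$ by \eqref{eq:shift}. By \eqref{eq:scales},
\[
\sum_s\nu(s)\leq\frac14+24e^SJ_M\,\ell\sum_{r>\ell}f(r)\leq\frac14+24e^SJ_MF(\ell)\leq\frac12 .
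\]
In \eqref{eq:paths} we use \eqref{eq:ends} for the first and the last step, and $\nu$ for the steps in between. The term $n=1$ gives $Cf(x-y)$ and the other terms give $C(f*g*f)(x-y)$, both summed over $x\in X$ and $y\in Y$.
\end{proof}

\section{Subexponential decay}\label{sec:subexp}

The mass of $\nu$ is small, but the constant in $\nu\leq Cf$ need not be. So the inequality $f*f\leq K_f(0)f$ alone does not control $g$. We use the argument of Kaleta, Schilling and Sztonyk instead: the next lemma is a lattice version of \cite[Lemmas 3.3 and 4.2]{KSS}.

\begin{lemma}\label{lem:KSS}
Let $f$ be subexponential and satisfy \textup{(A1)} and \textup{(A3)}. If $0\leq\nu\leq C_0f$ and $\sum_x\nu(x)\leq\frac12$, then $g\leq Cf$, where $C$ depends only on $f$ and $C_0$.
\end{lemma}

\begin{proof}
Choose $r\geq1$ such that $C_0\sum_{|x|\geq r}f(x)\leq\frac18$ and $C_0K_f(r)\leq\frac18$. Write $\nu=\nu_1+\nu_2$, where $\nu_1$ is the restriction of $\nu$ to $|x|<r$.

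For the short jumps, take $\xi>0$ with $e^{\xi r}\leq\frac54$. Then $\sum_x\nu_1(x)e^{\xi|x|}\leq\frac58$. Since $f$ is subexponential,
\[
\nu_1^{*j}(x)\leq(5/8)^je^{-\xi|x|}\leq C(5/8)^jf(x),\quad j\geq0 .
\]

For the long jumps, let $a_j=\sup_x\nu_2^{*j}(x)/f(x)$, so that $a_0=1/f(0)$. Split the sum
\[
\nu_2^{*(j+1)}(x)=\sum_y\nu_2(x-y)\,\nu_2^{*j}(y)
\]
at $|y|=r$. The part with $|y|\geq r$ is at most $C_0K_f(r)a_jf(x)$. For $|y|<r$ we use $f(x-y)\leq K_f(0)f(x)/f(r)$ and $\sum_y\nu_2^{*j}(y)\leq8^{-j}$. Thus $a_{j+1}\leq\frac18a_j+C8^{-j}$, which gives $a_j\leq C4^{-j}$.

By the binomial formula and $f*f\leq K_f(0)f$,
\[
\nu^{*n}=\sum_{j=0}^n\binom nj\nu_1^{*(n-j)}*\nu_2^{*j}\leq C(7/8)^nf .
\]
It remains to sum over $n$.
\end{proof}

\begin{lemma}\label{lem:ising}
Let $f$ satisfy \textup{(A1)}, let $D=2$, and let the only non-zero terms of $\Phi$ be $\Phi_{\{x,y\}}=-f(x-y)\sigma^3_x\sigma^3_y$, $x\neq y$. Then \textup{(A2)} holds, and for $r\geq1$ and $\Lambda\supset[0,r]$,
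\[
\Cov_{\Lambda,\beta}(\sigma^3_0,\sigma^3_r)\geq\max\big\{\tanh(\beta f(r)),\ \tanh(\beta f(1))^r\big\}.
\]
\end{lemma}

\begin{proof}
Condition (A2) holds because the interaction is two-body and $f$ is summable. The model is a classical ferromagnet with $\langle\sigma_x^3\rangle=0$. By Griffiths' inequalities \cite{Griffiths}, its two-point function does not increase when couplings are removed. Keep either the single coupling $\{0,r\}$ or the nearest-neighbour couplings in $[0,r]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:subexp}]
Assume a). Condition \eqref{eq:shift} holds because $f(r)f(1)\leq K_f(0)f(r+1)$. So Theorem~\ref{th:resolvent} applies to $\beta\Phi$, with the same data for all $\beta\in[0,\beta_0]$. By Lemma~\ref{lem:KSS} we have $f*g*f\leq CK_f(0)^2f$, and b) follows.

Assume b). Applied to the ferromagnet of Lemma~\ref{lem:ising}, it gives
\[
\liminf_{r\to\infty}r^{-1}\log f(r)\geq\log\tanh(\beta f(1)),\quad\beta>0 .
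\]
The right-hand side tends to $0$ as $\beta\to\infty$. Since $f$ is bounded, a) follows.
\end{proof}

\section{Exponential decay}\label{sec:exp}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Let $J$ be the supremum in \eqref{eq:expdecay}. The profile $f(r)=e^{-\kappa|r|}$ satisfies (A1) and \eqref{eq:shift}. Given $M$, take $\ell_M\geq\kappa^{-1}\log M$. Since $n(Z,\ell)\leq1+\ell^{-1}\diam Z$,
\[
\sum_{Z\ni x,y}M^{n(Z,\ell_M)}\|\Phi_Z\|\leq M\sum_{Z\ni x,y}e^{\kappa\diam Z}\|\Phi_Z\|\leq MJe^{-\kappa|x-y|}.
\]
So (A2) holds, and Theorem~\ref{th:resolvent} applies to $\beta\Phi$ with one kernel $\nu$ for all $\beta\in[0,\beta_0]$.

We have $\nu\leq Cf$ and $\sum_x\nu(x)\leq\frac12$. By dominated convergence there is $\mu\in(0,\kappa)$ with $\sum_x\nu(x)e^{\mu|x|}\leq\frac34$. The norm $\sum_x|u(x)|e^{\mu|x|}$ is submultiplicative under convolution. It is at most $4$ for $u=g$ and finite for $u=f$. Hence $(f*g*f)(x)\leq Ce^{-\mu|x|}$. For disjoint intervals $X$ and $Y$,
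\[
\sum_{x\in X}\sum_{y\in Y}e^{-\mu|x-y|}\leq(1-e^{-\mu})^{-2}e^{-\mu\dist(X,Y)},
\]
and the theorem follows.
\end{proof}

\section{Analyticity of the free energy}\label{sec:analytic}

\begin{proof}[Proof of Theorem~\ref{th:zeros}]
Choose common data for $\Psi$ and all $\beta\Phi$, $\beta\in[0,\beta_0]$. Take $\delta$ from \eqref{eq:scales}, and consider situation (I). By \eqref{eq:real} and \eqref{eq:expansion},
\[
\tr\exp\big(-\beta H^\Phi_\Lambda-zH^\Psi_\Lambda\big)=\tr e^{-H_0}\cdot\prod_{c\in\Ccal}\zeta_c\cdot\Xi(\Ccal).
\]
No factor vanishes, by Lemmas~\ref{lem:small} and~\ref{lem:polymer}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:pressure} and~\ref{cor:energy}]
Fix $\beta>0$. By Theorem~\ref{th:zeros}, the function
\[
p_\Lambda(z)=\frac1{|\Lambda|}\log\tr\exp\big(-\beta H^\Phi_\Lambda-zH^\Psi_\Lambda\big)
\]
has an analytic branch on $|z|<\delta$ that is real for real $z$. Both Hamiltonians have norm at most $C|\Lambda|$, so $\operatorname{Re}p_\Lambda\leq C$ and $|p_\Lambda(0)|\leq C$. The Borel--Carath\'eodory inequality gives
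\begin{equation}\label{eq:BC}
|p_\Lambda(z)|\leq C,\quad|z|\leq\delta/2,
\end{equation}
uniformly in $\Lambda$.

In the translation invariant case, $p_{[1,N]}(z)\to p(\beta\Phi+z\Psi)$ for real $z$. By \eqref{eq:BC} and Vitali's theorem, the limit is analytic near $z=0$. Taking $\Psi=\Phi$ gives analyticity in $\beta$. Replacing $\beta\Phi$ by $\Phi+s\Psi$ gives analyticity in $s$. This proves Corollary~\ref{cor:pressure}.

For $\Psi=\Phi$, the $n$th cumulant of $H_\Lambda$ is $(-1)^n|\Lambda|\,p_\Lambda^{(n)}(0)$. The cumulant bound follows from \eqref{eq:BC} and Cauchy's estimate. In the same way,
\[
\log\big\langle e^{z(H_\Lambda-\langle H_\Lambda\rangle)}\big\rangle\leq Cz^2|\Lambda|,\quad z\in[-\delta/4,\delta/4].
\]
The tail bound is trivial unless $s\leq2\|H_\Lambda\|\leq C|\Lambda|$. In that range, apply the exponential Chebyshev inequality with $z=\pm c's/|\Lambda|$ and a sufficiently small constant $c'>0$.
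\end{proof}

\end{document}
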